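\documentclass[a4paper,USenglish,cleveref,autoref,thm-restate]{lipics-v2021}

\usepackage[algoruled,vlined,linesnumbered]{algorithm2e}

\newcommand*{\Otilde}{\widetilde{O}}
\newcommand*{\Part}{\mathcal{P}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\poly}{\mathsf{poly}}
\newcommand*{\eps}{\varepsilon}

\title{Deterministic Small Cuts in Near-Diameter Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}

\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Distributed algorithms}
\keywords{CONGEST model, edge connectivity, low-congestion shortcuts, tree packing}

\nolinenumbers
\hideLIPIcs

\begin{document}

\maketitle

\begin{abstract}
	The \emph{edge connectivity} $\lambda$ of a network is the least number of edges whose failure disconnects it.
	Daga, Henzinger, Nanongkai, and Saranurak [STOC'19] asked whether a network with $n$ vertices and diameter $D$
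	can decide $\lambda \le k$ within $\mathsf{poly}(k,D,\log n)$ rounds of the CONGEST model.
	Parter [DISC'19] achieved $(kD\log n)^{O(k)}$ rounds, which settles the case of constant $k$.

	We answer the question for all $k$ with an algorithm that is deterministic and linear in the diameter.
	It finds a minimum cut in $\widetilde{O}(\lambda^5 D)$ rounds
	and a $(1{+}\varepsilon)$-approximate one in $\widetilde{O}(\lambda^2 D/\varepsilon^3)$ rounds.
	For $\lambda = 3$, the previous deterministic bound without a $\sqrt{n}$ term was $O(D^2)$.

	Our main tool is an additive relaxation of the minimum spanning tree problem.
	For edge weights $w$, a breadth-first search tree $T$, and a parameter $\delta$,
	we deterministically compute in $\widetilde{O}(D/\delta)$ rounds a connected spanning subgraph
	that outweighs a minimum spanning tree by at most $\delta \cdot w(T)$.
\end{abstract}

\section{Introduction}
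\label{sec:intro}

Communication networks have to keep working when some of their connections fail.
The most basic measure of this ability is the edge connectivity,
and a minimum cut shows where the network is weakest.
Often no single participant knows the whole topology,
so the network has to find such a cut by exchanging messages.
Many networks of interest are large but have small diameter and small connectivity.
One would like the time spent on them to depend on the latter two quantities, and hardly at all on the size.

We work in the CONGEST model.
The network is a connected multigraph $G = (V,E)$ with $n \ge 2$ vertices, $m \le \poly(n)$ edges, no loops, and diameter $D$.
Each vertex has a unique identifier of $O(\log n)$ bits and initially knows only its incident edges.
In every synchronous round, a vertex may send $O(\log n)$ bits to each neighbor.\footnote{%
	Parallel edges do not increase the bandwidth.
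	Our results therefore also hold for polynomially bounded positive integer capacities,
	with $\lambda$ denoting the minimum capacity of a cut.
	We write $\Otilde$ and $\widetilde{\Omega}$ to hide factors polylogarithmic in $n$.
}

\begin{definition}[cuts, edge connectivity]
\label{def:cut}
	A \emph{cut} is a vertex set $\emptyset \neq S \subsetneq V$.
	Its \emph{size} is the cardinality of the set $\partial(S)$ of edges with exactly one endpoint in $S$.
	The \emph{edge connectivity} $\lambda$ is the minimum size of a cut.
	An algorithm \emph{computes} the cut $S$ if every vertex learns $|\partial(S)|$ and whether it belongs to $S$.
\end{definition}

For unrestricted $\lambda$, the randomized complexity of the problem is well understood.
Das Sarma et al.~\cite{DasSarma12} proved that $\widetilde{\Omega}(\sqrt{n}+D)$ rounds are necessary
in the presence of capacities, even for an approximation.
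Ghaffari and Kuhn~\cite{GK13} as well as Nanongkai and Su~\cite{NS14} gave approximation algorithms that meet this bound.
The latter also obtained a deterministic exact algorithm with $\Otilde(\lambda^4(\sqrt{n}+D))$ rounds.
Dory, Efron, Mukhopadhyay, and Nanongkai~\cite{DEMN21} solved the exact problem
in $\Otilde(\sqrt{n}+D)$ rounds using randomization.
Ghaffari and Zuzic~\cite{GZ22} then replaced the $\sqrt{n}$ term by the quality of the low-congestion shortcuts
that can be constructed in the network.

The hard instances, however, have large connectivity.
Pritchard and Thurimella~\cite{PT11} showed that cuts of size at most $2$ can be found in $O(D)$ rounds.
This led Daga, Henzinger, Nanongkai, and Saranurak~\cite{DHNS19} to ask
whether $\lambda \le k$ can be tested in $\poly(k,D,\log n)$ rounds.
Daga~\cite{Daga20} gave deterministic algorithms with $O(D)$ rounds for $k \le 2$ and $O(D^2)$ rounds for $k = 3$.
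Parter~\cite{Parter19} treated arbitrary $k$ with the fault-tolerant sampling technique of Weimann and Yuster~\cite{WY13}.
She also derandomized it, which was developed further by Karthik and Parter~\cite{KP24}.
The resulting algorithms take $(kD\log n)^{O(k)}$ rounds.
They search a family of subgraphs in which every set of $k$ edges is separated from a short path avoiding it.
Such families can require size exponential in $k$~\cite{KP24},
so a polynomial bound calls for a different approach.

Our first result answers the question of Daga et al.\ for all $k$, and it does so without randomness.
The exponent of the diameter drops from $O(k)$ to $1$.
\Cref{table:results} compares the result with the earlier work.

\begin{table}[t]
\caption{Algorithms for the exact minimum cut of a general network in the CONGEST model.}
\label{table:results}
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccc}
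\textbf{Connectivity} & \textbf{Rounds} & \textbf{Randomization} & \textbf{Reference}\\
\noalign{\hrule height 1pt}
any & $\Otilde(\lambda^4(\sqrt{n}+D))$ & deterministic & \cite{NS14}\\
any & $\Otilde(\sqrt{n}+D)$ & randomized & \cite{DEMN21}\\
$\lambda \le 2$ & $O(D)$ & randomized & \cite{PT11}\\
$\lambda \le 2$ & $O(D)$ & deterministic & \cite{Daga20}\\
$\lambda = 3$ & $O(D^2)$ & deterministic & \cite{Daga20}\\
any & $(\lambda D \log n)^{O(\lambda)}$ & deterministic & \cite{KP24,Parter19}\\
any & $\Otilde(\lambda^5 D)$ & deterministic & \autoref{thm:exact}
\end{tabular}
\end{table}

\begin{theorem}
\label{thm:exact}
	There is a deterministic CONGEST algorithm that computes a minimum cut in $O(\lambda^5 D \log^9 n)$ rounds.
	Moreover, given an integer $1 \le k \le m$, one can deterministically decide whether $\lambda \le k$
	in $O(k^5 D \log^8 n)$ rounds.
\end{theorem}

The algorithm needs no prior knowledge of $\lambda$, and all local computations take polynomial time.
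Since $\Omega(D)$ rounds are necessary, the bound is optimal up to polylogarithmic factors
whenever $\lambda$ is polylogarithmic.
The dependence on $\lambda$ improves if an approximation suffices.

\begin{theorem}
\label{thm:approx}
	For any $0 < \eps \le 1$, there is a deterministic CONGEST algorithm that computes
	a cut of size at most $(1{+}\eps)\lambda$ in $O(\lambda^2 \eps^{-3} D \log^9 n)$ rounds.
\end{theorem}

Both algorithms pack spanning trees, as do those in~\cite{DEMN21,GZ22,NS14}.
The usual way to find the next tree is a minimum spanning tree (MST) computation.
We cannot afford that, since approximating the MST within any polynomial factor
requires $\widetilde{\Omega}(\sqrt{n})$ rounds already for logarithmic diameter~\cite{DasSarma12}.
We show that this obstacle disappears if a certain \emph{additive} error is allowed.

Fix a breadth-first search (BFS) tree $T$ of $G$.
For edge weights $w$ and a subgraph or edge set $K$, let $w(K)$ be the total weight of its edges.
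Ties between weights are broken by edge identifiers, so minimum spanning forests are unique.

\begin{definition}[relaxed forests]
\label{def:relaxed}
	Let $H$ be a spanning subgraph of $G$, let $w$ be non-negative weights on $E$, and let $\delta > 0$.
	An $(H,w,\delta)$\emph{-relaxed forest} is a forest $Q$ on the vertex set $V$
	whose edges are divided into \emph{real edges} and \emph{links}.
	Links need not be edges of $G$.
	Every edge $q$ of $Q$ has a \emph{support} $K_q$, which is a subtree of $G$ containing both endpoints of $q$.
	We require the following.
	\begin{enumerate}
		\item Each real edge belongs to the minimum spanning forest of $(H,w)$ and is its own support.
		\item The sum of $w(K_q)$ over all links $q$ is at most $\delta \cdot w(T)$.
		\item The endpoints of each edge of $H$ lie in the same tree of $Q$.
	\end{enumerate}
\end{definition}

If $H = G$, then $Q$ is a tree, and the union of the supports is a connected spanning subgraph of $G$
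that is at most $\delta \cdot w(T)$ heavier than the MST.
In this case, deleting one edge of $Q$ splits $V$ into two sides.
We call these the \emph{fundamental cuts} of $Q$; their sizes are measured in $G$.

\begin{theorem}
\label{thm:forest}
	Let $H$ be a spanning subgraph of $G$, let $w$ be non-negative integer weights of size at most $\poly(n)$,
	and let $1/\poly(n) \le \delta \le 1$.
	An $(H,w,\delta)$-relaxed forest $Q$ can be computed deterministically in $O(\delta^{-1} D \log^7 n)$ rounds.
	Each vertex learns a name for its tree in $Q$, the number of edges of $G$ leaving that tree,
	and the number of supports that contain each of its incident edges.
	If $H = G$, a smallest fundamental cut of $Q$ can be computed within the same bound.
\end{theorem}

We do not claim that the exponent of $\lambda$ in \autoref{thm:exact} is optimal.
As observed by Parter~\cite{Parter19}, the lower bound of Ghaffari and Kuhn~\cite{GK13} for unweighted graphs
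amounts to $\widetilde{\Omega}(\lambda D)$ on their instances.
We leave open whether a deterministic algorithm can match it.
\vspace*{.5em}

\noindent
\textbf{Outline.}
\autoref{sec:overview} explains the ideas and their relation to known techniques.
We construct relaxed forests in \autoref{sec:forest} and evaluate their fundamental cuts in \autoref{sec:fundamental},
which together prove \autoref{thm:forest}.
\Cref{thm:exact,thm:approx} are derived in \autoref{sec:mincut}.

\section{Overview}
\label{sec:overview}

We first recall how tree packings yield minimum cuts and why this is slow in a distributed network.
We then describe how the additive error removes the bottleneck.
\vspace*{.5em}

\noindent
\textbf{The tree packing framework.}
Suppose that a collection of spanning trees crosses a minimum cut fewer than two times on average.
Then some tree crosses it exactly once, and the cut is a fundamental cut of that tree.
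Such collections are built greedily, each tree being an MST for weights that grow with the previous use of an edge.
This approach is due to Karger~\cite{Karger00} and Thorup~\cite{Thorup07};
Nanongkai and Su~\cite{NS14} implemented it in the CONGEST model.
De Vos and Christiansen~\cite{dVC25} proved that $O(\lambda^3 \log m)$ greedy trees suffice
if one also inspects the trivial cuts of certain contracted graphs.
We use the same dichotomy and prove a version of it for relaxed forests.
\vspace*{.5em}

\noindent
\textbf{The communication bottleneck.}
Distributed MST algorithms follow Bor\r{u}vka and merge clusters in $O(\log n)$ phases.
A cluster may have much larger diameter than the network.
The shortcut framework of Ghaffari and Haeupler~\cite{GH16} therefore lets clusters borrow edges for their communication.
In the tree-restricted variant of Haeupler, Izumi, and Zuzic~\cite{HIZ16}, see also~\cite{GH21},
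a cluster borrows the edges of $T$ above its vertices until too many clusters compete for the same edge.
The borrowed edges form subtrees called \emph{blocks}, and communication is fast if a cluster has few of them.
In general networks, some clusters inevitably end up with many blocks.
\vspace*{.5em}

\noindent
\textbf{Merging along crowded blocks.}
Our observation is that many blocks are just as useful as few.
We stop a block as soon as it meets the block of any other cluster.
The two blocks then connect the two clusters.
Since all blocks are edge-disjoint parts of $T$, a cluster with more than $b$ blocks has at least $b$
such connections to choose from.
If each of these clusters picks its cheapest one, the total weight is at most $2\,w(T)/b$.
So a cluster either communicates fast enough to find its MST edge,
or it can merge with some other cluster at almost no cost.
In both cases the number of clusters goes down.

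One difficulty remains.
Merging two slow clusters at arbitrary points may multiply their radius by a constant,
which would add up to a polynomial factor over all phases.
We therefore form blocks only for the \emph{core} of a cluster, the ball of radius $3b$ around its leader.
If the core has few blocks, they shrink the radius by $b$ and we repeat.
Otherwise, the cheap connection runs from core to core,
and merging along it increases the radius only by an additive $O(b)$.
\vspace*{.5em}

\noindent
\textbf{Absorbing the error.}
When testing for a cut of size $k$, the packing can afford trees of weight almost $\frac{2}{k}\, w(E)$.
The additional weight $\delta \cdot w(T) \le \delta \cdot w(E)$ of the links is negligible against this
once $\delta$ is a small multiple of $\eps/k$.
We charge each link to the edges of its support, in the same way as a real edge.
A single exponential potential, as in the packing algorithms of Plotkin, Shmoys, and Tardos~\cite{PST95}
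and Young~\cite{Young95}, then keeps both kinds of edges from crossing any small cut too often.
No random choices are needed.

\section{Relaxed Forests}
\label{sec:forest}

Let $H$, $w$, and $\delta$ be as in \autoref{thm:forest}.
Let $L = O(\log n)$ be the smallest integer with $(5/6)^L\, n < 1$, and set
\begin{equation*}
	b = \left\lceil \frac{14 L^2}{\delta} \right\rceil
	\qquad\text{and}\qquad
	R = 7bL.
\end{equation*}
The algorithm has $L$ phases, and $R$ will bound the radius of all clusters.

\subsection{Preliminaries}
\label{sec:forest_prelims}

In $O(D)$ rounds, the network deterministically elects a root $r$~\cite{Peleg90} and builds the BFS tree $T$.
All vertices learn $n$, $m$, and the height of $T$, which lies between $D/2$ and $D$.
Global sums and minima of $O(\log n)$-bit values are computed on $T$ in $O(D)$ rounds.
The vertices can calculate the round bounds of all subroutines below and thus stay synchronized.

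A \emph{channel} is a rooted subtree of $G$, no higher than $T$, in which some vertices are designated as \emph{ports}.
It has a name of $O(\log n)$ bits, and each of its vertices knows its parent and children in the channel.
In one \emph{step}, every channel computes the sum or minimum of $O(\log n)$-bit values supplied by its vertices
and reports the result to all of them.
This is a convergecast followed by a broadcast.
The \emph{congestion} is the maximum number of channels that use an edge between the same two vertices.
With congestion $c$, a step takes $O(cD)$ rounds,
since $c$ rounds suffice to simulate one round of all channels.

We maintain a partition of $V$ into \emph{clusters}.
A cluster $C$ has a \emph{leader} in $C$, whose identifier is the name of $C$.
It also owns a set of channels whose ports all lie in $C$.
The other vertices of these channels may belong to any cluster.
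Let $\Gamma_C$ be the graph on $C$ in which two vertices are adjacent if they are ports of a common channel owned by $C$.
The \emph{level} of a vertex is its distance from the leader in $\Gamma_C$,
and the \emph{radius} of $C$ is the maximum level.

\begin{lemma}
\label{lem:sweep}
	Suppose that all clusters have radius at most $R$.
	In $O(R)$ steps, each vertex can learn its leader, its level,
	and the sum or minimum of $O(\log n)$-bit values held by the vertices of its cluster.
\end{lemma}

\begin{proof}
	We run a BFS in all graphs $\Gamma_C$ from the leaders.
	To discover level $i$, each channel that has a port of level $i{-}1$ and none of smaller level
	announces the port of level $i{-}1$ with the least identifier.
	We call that port the head of the channel.
	Each newly reached vertex selects one channel through which it was reached.
	We then go through the levels from $R$ down to $1$.
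	A channel combines the partial results of the vertices that selected it and hands the outcome to its head.
	Every value is thereby counted exactly once.
	Finally, the leader sends its identifier and the result in the opposite direction.
	Each level needs $O(1)$ steps.
\end{proof}

We refer to one application of \autoref{lem:sweep}, in all clusters at once, as a \emph{sweep}.

\subsection{Crowded Blocks}
\label{sec:forest_blocks}

We distinguish the clusters by their radius.

\begin{definition}[short and long clusters, cores]
\label{def:core}
	A cluster is \emph{short} if its radius is at most $3b$, and \emph{long} otherwise.
	Its \emph{core} is the set of its vertices of level at most $3b$.
\end{definition}

Let $\X$ be a collection of long clusters.
We process $T$ from the leaves to the root, where each vertex sends at most one cluster name to its parent.
The set $A_v$ of a vertex $v$ consists of the names received from its children and,
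if $v$ lies in the core of a cluster in $\X$, the name of that cluster.
If $|A_v| = 1$ and $v \neq r$, then $v$ \emph{forwards} this one name to its parent.
Otherwise, it forwards nothing.
This takes $O(D)$ rounds.

\begin{definition}[blocks]
\label{def:block}
	Let $v$ be a vertex that forwards nothing and let $C \in A_v$.
	The \emph{block} of $C$ with \emph{top} $v$ is the maximal subtree of $T$ rooted at $v$
	all of whose edges carried the name $C$.
	It is a channel whose ports are the core vertices of $C$ that it contains.
	The block is \emph{crowded} if $|A_v| \ge 2$.
\end{definition}

A block may consist of its top alone.
Every block has a port, because names originate only at core vertices.
The port with the least identifier is the \emph{representative} of the block.

\begin{observation}
\label{obs:blocks}
	The blocks are pairwise edge-disjoint.
	For each $C \in \X$, the port sets of the blocks of $C$ partition the core of $C$,
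	and at most one of these blocks is not crowded.
\end{observation}

Indeed, each edge carries at most one name.
Following that name upwards from an edge, or from a core vertex, leads to a unique first vertex that forwards nothing.
A block that is not crowded must have top $r$.

The next two lemmas treat clusters with few and with many blocks, respectively.

\begin{lemma}
\label{lem:few}
	If $C \in \X$ has at most $b$ blocks, then adding them to the channels of $C$
	decreases the radius of $C$ by at least $b$.
\end{lemma}

\begin{proof}
	The core induces a connected subgraph of $\Gamma_C$ that contains the leader.
	After the addition, its vertices are partitioned into at most $b$ cliques.
	A shortest path in this subgraph visits at most two vertices of each clique.
	Hence, all vertices of the old core now have level less than $2b$.
	A vertex of old level $i > 3b$ is at distance $i-3b$ from the old core,
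	so its new level is less than $i-b$.
	The claim follows as the old radius was larger than $3b$.
\end{proof}

At each vertex $v$ with $|A_v| \ge 2$, we order the blocks with top $v$ cyclically by the names of their clusters.
Let $\beta^+$ be the successor of a crowded block $\beta$.
Note that $\beta$ and $\beta^+$ belong to different clusters and share only the vertex $v$.
The \emph{link of} $\beta$ joins the representatives of $\beta$ and $\beta^+$.
Its support is the tree $\beta \cup \beta^+$, and its \emph{price} is $w(\beta)+w(\beta^+)$.

\begin{lemma}
\label{lem:many}
	Let every cluster in $\X$ with more than $b$ blocks choose a link of minimum price among those of its crowded blocks.
	The chosen links have total price at most $2\, w(T)/b$.
\end{lemma}

\begin{proof}
	The map $\beta \mapsto \beta^+$ permutes the crowded blocks, which are edge-disjoint subtrees of $T$.
	The prices of all their links thus sum to at most $2\, w(T)$.
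	By \autoref{obs:blocks}, a cluster with more than $b$ blocks has at least $b$ crowded ones.
	Its cheapest link accounts for at most a $1/b$ fraction of the total price of its links.
\end{proof}

\subsection{Merging Algorithm}
\label{sec:forest_algorithm}

\autoref{alg:forest} starts with singleton clusters.
A cluster is \emph{active} if some edge of $H$ leaves it.
In each phase, every active cluster obtains a \emph{pointer} to another cluster, its \emph{target}.
The pointer is either a link or an edge of $H$.
We regard its support as a channel whose ports are the two endpoints,
so the two clusters can exchange messages.
This channel is not owned by either of them for the time being.

\begin{algorithm}[t]
\caption{Construction of an $(H,w,\delta)$-relaxed forest.}
\label{alg:forest}
	$Q \gets (V,\emptyset)$; make each vertex a cluster without channels\;
	\For{$j = 1$ \KwTo $L$}
	{
		\For{$i = 1$ \KwTo $7L$}
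		{
			$\X \gets$ active long clusters without a pointer\;
			compute the cores and blocks of $\X$\;
			\ForEach{$C \in \X$}
			{
				\eIf{$C$ \textup{has at most} $b$ \textup{blocks}}
					{add these blocks to the channels of $C$\;}
					{pointer of $C \gets$ cheapest link of a crowded block of $C$\;}
			}
		}
		\ForEach{\textup{active cluster} $C$ \textup{without a pointer}}
			{pointer of $C \gets$ lightest edge of $H$ leaving $C$\; \label{line:real}}
		color the active clusters with $6$ colors such that each differs from its target\; \label{line:color}
		\ForEach{\textup{active cluster} $S$ \textup{of the most frequent color}}
			{add the pointer of $S$ to $Q$ and merge $S$ into its target\; \label{line:merge}}
		discard all other pointers\;
	}
\end{algorithm}

The target of a pointer is always active.
For a link, it is a member of $\X$, and for an edge of $H$, that edge leaves the target as well.
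The pointers therefore form a loopless digraph of out-degree $1$ on the active clusters.
The algorithm of Cole and Vishkin~\cite{CV86} properly colors such a digraph with $6$ colors in $O(\log^* n)$ iterations,
where in each iteration a node only needs the current color of its out-neighbor.
This implements Line~\ref{line:color}.

The clusters of the most frequent color, with ties broken in a fixed way, are the \emph{satellites} of the phase.
Their targets are the \emph{centers}.
No center is a satellite, so the merges in Line~\ref{line:merge} form disjoint stars.
A merged cluster keeps the leader of its center.
It owns all channels of the center and the satellites, as well as the supports of the pointers of the satellites.
Each phase starts without pointers.
We write $\Part_j$ for the partition after phase $j$, and $\Part_0$ for the partition into singletons.

\subsection{Correctness and Analysis}
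\label{sec:forest_correctness}

We first show that the radius grows only additively.

\begin{lemma}
\label{lem:radius}
	Every cluster in $\Part_j$ has radius at most $7bj$.
	In particular, no radius ever exceeds $R$.
\end{lemma}

\begin{proof}
	The claim is clear for $j = 0$.
	Suppose that all radii are at most $R' = 7b(j{-}1)$ at the start of phase $j$.
	Before the merges, the leaders stay the same and clusters only gain channels, so no level increases.
	A cluster that is long when it reaches Line~\ref{line:real} was in $\X$ in all $7L$ iterations
	and had at most $b$ blocks each time.
	By \autoref{lem:few}, its radius would have dropped by $7bL > R'$, which is impossible.
	Thus, only short clusters choose an edge of $H$.

	The vertices of a center, or of a cluster that does not merge, keep a level of at most $R'$.
	Consider a satellite $S$ whose pointer joins $x \in S$ to a vertex $y$ of the center.
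	If the pointer is an edge of $H$, then $S$ is short, and all its vertices are within distance $6b$ of $x$ in $\Gamma_S$.
	Their new levels are at most $R' + 1 + 6b$.
	If the pointer is a link, then $x$ and $y$ were core vertices when it was chosen,
	so both have level at most $3b$ before the merge.
	We walk from the new leader to $y$, to $x$, to the old leader of $S$, and from there to any vertex of $S$.
	This takes at most $3b + 1 + 3b + R'$ hops.
	Both bounds are at most $R' + 7b$.
\end{proof}

\begin{lemma}
\label{lem:relaxed}
	\autoref{alg:forest} computes an $(H,w,\delta)$-relaxed forest $Q$
	whose trees span the clusters of $\Part_L$.
\end{lemma}

\begin{proof}
	Each satellite is attached to its center by exactly one new edge.
	By induction, $Q$ always consists of one spanning tree per cluster.
	We verify the properties in \autoref{def:relaxed}.

	A real edge is the lightest edge of $H$ leaving some vertex set.
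	It thus belongs to the minimum spanning forest of $(H,w)$.
	This does not require the set to be connected in $H$.

	The inner loop has $7L^2$ iterations in total.
	By \autoref{lem:many}, the supports of all links ever chosen have total weight
	at most $7L^2 \cdot 2\, w(T)/b \le \delta \cdot w(T)$.

	An inactive cluster never takes part in a merge and so stays inactive.
	In each phase, at least a sixth of the active clusters are satellites.
	The number of active clusters after $L$ phases is therefore at most $(5/6)^L\, n < 1$.
	That means no edge of $H$ joins two clusters of $\Part_L$.
\end{proof}

\begin{lemma}
\label{lem:rounds}
	A sweep takes $O(\delta^{-1} D \log^5 n)$ rounds,
	and \autoref{alg:forest} takes $O(\delta^{-1} D \log^7 n)$ rounds.
\end{lemma}

\begin{proof}
	In one iteration of the inner loop, an edge lies in at most one block,
	and a block lies in the supports of at most two links.
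	In one phase, at most two pointers from Line~\ref{line:real} join the same two vertices.
	So all channels created during the algorithm together have congestion at most $21L^2+2L = O(\log^2 n)$,
	and a step takes $O(D\log^2 n)$ rounds.
	The bound for a sweep now follows from \Cref{lem:sweep,lem:radius} and $R = O(\delta^{-1}\log^3 n)$.

	An iteration of the inner loop starts with $O(1)$ sweeps to determine the levels and $\X$.
	The blocks are formed in $O(D)$ rounds.
	In $O(1)$ steps, each block finds its representative and its weight,
	and each top tells its crowded blocks the prices of their links.
	The representatives then supply the inputs for two sweeps, in which each cluster counts its blocks
	and finds its cheapest link.
	Another $O(1)$ steps inform the vertices of the chosen supports.

	After neighbors exchange their cluster names, one sweep finds the lightest edge of $H$ leaving each cluster
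	or detects that there is none.
	Each iteration of the coloring needs $O(1)$ sweeps and steps, the most frequent color is found on $T$,
	and the merges need $O(1)$ sweeps and steps.
	Hence, a phase takes the time of $O(L+\log^* n)$ sweeps, and the algorithm that of $O(\log^2 n)$ sweeps.
\end{proof}

Every vertex knows which of the channels through it are supports of edges of $Q$.
One last sweep counts the edges of $G$ leaving each cluster of $\Part_L$.
This proves \autoref{thm:forest} except for its statement about fundamental cuts.

\section{Fundamental Cuts}
\label{sec:fundamental}

Now let $H = G$, so $\Part_L = \{V\}$ and $Q$ is a tree.
We root $Q$ at $r$.
In this section, parents, depths, and ancestors refer to $Q$, and each vertex is its own ancestor.
Let $Q_v$ be the vertex set of the subtree of $v$.
The tree may be very deep, but the partitions $\Part_0, \dots, \Part_L$ allow us to compute on it.
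The vertices remember the leaders and channels of every $\Part_j$ and can thus run sweeps on any of these partitions.
Also, the endpoints of all edges of $Q$ can exchange messages over the supports in $O(1)$ steps.

\begin{lemma}
\label{lem:treesums}
	Let each vertex $u$ hold an integer $a(u)$ of $O(\log n)$ bits.
	In the time of $O(\log n)$ sweeps, each vertex $v$ can learn its parent,
	the \emph{subtree sum} $\sum_{u \in Q_v} a(u)$,
	and the \emph{path sum} of $a(u)$ over all ancestors $u$ of $v$.
\end{lemma}

\begin{proof}
	For the subtree sums, we subtract $\sum_{u \in V} a(u)$ from the value of $r$, so that the values sum to zero.
	We go through $j = L, \dots, 1$ with the invariant that the current values sum to zero on each cluster of $\Part_j$.
	Every satellite $S \in \Part_{j-1}$ of phase $j$ computes the sum $s$ of its current values.
	If its pointer joins $x \in S$ to $y$, we move the amount $s$ from $x$ to $y$.
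	Afterwards, the sum is zero on each satellite and hence also on each center.

	In the end, all values are zero, and each edge $\{x,y\}$ of $Q$ was used for exactly one move.
	The amount moved from $x$ to $y$ must then equal the initial total on the side of $x$ in $Q-\{x,y\}$.
	For the input $a \equiv 1$, that total is positive if and only if $x$ is the child of $y$.
	One run therefore identifies the parents, and a second run gives the subtree sums of $a$.

	For the path sums, we seek values $\varphi$ with $\varphi(v)-\varphi(p) = a(v)$ for each vertex $v$ with parent $p$.
	We start from $\varphi \equiv 0$ and go through $j = 1, \dots, L$.
	Each satellite of phase $j$ adds the same constant to all its values so that the equation of its pointer holds.
	This preserves the equations inside the clusters of $\Part_{j-1}$.
	Finally, all vertices add $a(r)-\varphi(r)$.

	Both computations use $O(1)$ sweeps and steps per phase, and all numbers are polynomially bounded.
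\end{proof}

The rest is standard.
We combine Karger's formula~\cite{Karger00} for the fundamental cuts
with a heavy-light decomposition~\cite{ST83}; compare~\cite{GZ22,NS14}.
We include the argument because the edges of $Q$ need not be edges of the network.

\begin{lemma}
\label{lem:fundamental}
	A smallest fundamental cut of $Q$ can be computed in $O(\delta^{-1} D \log^7 n)$ rounds.
\end{lemma}

\begin{proof}
	Let $g(z)$ be the number of edges of $G$ whose endpoints have lowest common ancestor $z$.
	For every $v \neq r$, it holds that
	\begin{equation}
	\label{eq:karger}
		|\partial(Q_v)| = \sum_{z \in Q_v} \big(\deg_G(z) - 2\, g(z)\big).
	\end{equation}
	So the main task is to compute $g$.

	Call $v \neq r$ \emph{light} if $|Q_v| \le |Q_p|/2$ for its parent $p$, and \emph{heavy} otherwise.
	A vertex has at most one heavy child and at most $\log_2 n$ light ancestors.
	We number the light ancestors from the root downwards.
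	By \autoref{lem:treesums}, each vertex learns its depth, whether it is light, and its number of light ancestors.
	With two further path sums for each $i \le \log_2 n$, it learns the identifier and depth of its $i$-th light ancestor.
	Neighbors in $G$ exchange this information in $O(\log n)$ rounds.

	Consider an edge $\{u,v\} \in E$.
	Let $i$ be the smallest index for which $u$ and $v$ do not have a common $i$-th light ancestor.
	Let $z_u$ be the parent of the $i$-th light ancestor of $u$ if that ancestor exists, and $z_u = u$ otherwise.
	Define $z_v$ in the same way.
	Below their last common light ancestor, or below $r$ if $i = 1$,
	the root paths of $u$ and $v$ follow the same chain of heavy children.
	They end or leave that chain at $z_u$ and $z_v$, respectively.
	The lowest common ancestor is thus the one of $z_u$ and $z_v$ with smaller depth, and both endpoints know these depths.
	Say it is $z_u$, where a tie is broken by the identifiers of $u$ and $v$.
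	If $z_u = u$, then $u$ counts the edge towards $g(u)$.
	Otherwise, it increments a counter $a_i(u)$.

	Let $x$ be a vertex that is its own $i$-th light ancestor.
	The subtree sum of $a_i$ at $x$ is the number of edges that were assigned to the parent of $x$ by vertices in $Q_x$.
	We compute these sums for all $i$, and each light vertex reports its sum to its parent.
	Now every $z$ knows $g(z)$.

	One more subtree sum evaluates \eqref{eq:karger}.
	We find a minimizing vertex $v \neq r$ on $T$ and mark $Q_v$ by a path sum.
	In total, we applied \autoref{lem:treesums} $O(\log n)$ times, and the bound follows from \autoref{lem:rounds}.
\end{proof}

This completes the proof of \autoref{thm:forest}.

\section{Minimum Cuts}
\label{sec:mincut}

We describe a test that receives a positive integer $k \le 2m$ and an accuracy $\eps$,
where $1/\eps \le \poly(n)$ is a positive integer.
It always returns a cut.
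If $\lambda \le k$, that cut has size at most $(1{+}\eps)k$.
The parameters are
\begin{equation*}
	\eta = \frac{\eps}{16}, \qquad
	\delta = \frac{2\eta}{k}, \qquad
	\rho = \frac{2(1-7\eta)}{k}, \qquad
	\tau = \left\lceil \frac{k \ln (2m)}{\eta^2} \right\rceil, \qquad
	M = \frac{m}{\eta}.
\end{equation*}

\subsection{Packing Relaxed Trees}
\label{sec:mincut_packing}

\autoref{alg:test} maintains a \emph{load} $\ell(e)$ for each edge.
The weights are exponential in the loads.
They are scaled and rounded to integers between $1$ and $M$ so that they fit into a message.

\begin{algorithm}[t]
\caption{Test with parameters $k$ and $\eps$.}
\label{alg:test}
	$\ell(e) \gets 0$ for all $e \in E$\;
	\For{$t = 1$ \KwTo $\tau$}
	{
		$\ell^* \gets \max_{e \in E} \ell(e)$\;
		$w(e) \gets \lceil M (1{+}\eta)^{\ell(e)-\ell^*} \rceil$ for all $e \in E$\;
		compute a $(G,w,\delta)$-relaxed forest $Q$; let $E_Q$ be its set of real edges\;
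		\lIf{$w(E_Q) > \rho \cdot w(E)$}{\Return the cut from \autoref{lem:heavy}} \label{line:heavy}
		record a smallest fundamental cut of $Q$\;
		$\ell(e) \gets \ell(e) + \min\{2,\, |\{q \in E(Q) \mid e \in K_q\}|\}$ for all $e \in E$\; \label{line:load}
	}
	\Return the smallest recorded cut\;
\end{algorithm}

If the real edges of some tree are too heavy, we find a small cut directly.

\begin{lemma}
\label{lem:heavy}
	If $w(E_Q) > \rho \cdot w(E)$ holds in Line~\ref{line:heavy},
	then a cut of size less than $(1{+}\eps)k$ can be computed in $O(\delta^{-1} D \log^7 n)$ rounds.
\end{lemma}

\begin{proof}
	For an integer $1 \le \theta \le M$, let $E_\theta = \{e \in E \mid w(e) \ge \theta\}$.
	We have
	\begin{equation*}
		\sum_{\theta = 1}^{M} \big( |E_Q \cap E_\theta| - \rho\, |E_\theta| \big) = w(E_Q) - \rho \cdot w(E) > 0.
	\end{equation*}
	So some $\theta$ satisfies $|E_Q \cap E_\theta| > \rho\, |E_\theta|$.
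	We find one by repeatedly halving the range of summation and keeping a half with positive sum.
	The contribution of an edge to such a sum is known to its endpoints, so this takes $O(D \log n)$ rounds.

	Let $H = G-E_\theta$, and let $h$ be its number of connected components.
	By Kruskal's algorithm, the MST of $(G,w)$ has exactly $h-1$ edges in $E_\theta$.
	It contains $E_Q$, whence $h > \rho\, |E_\theta| + 1$.

	Let $w'$ be $1$ on $E_\theta$ and $0$ elsewhere.
	We compute an $(H,w',\delta)$-relaxed forest $Q'$.
	By properties 1 and 3 of \autoref{def:relaxed}, the vertex sets of its trees
	are the connected components of $H$ after adding the links of $Q'$.
	If a link joins different components of $H$, its support contains an edge of $E_\theta$.
	By property 2, there are at most $\delta \cdot w'(T) \le \delta\, |E_\theta|$ such links.
	Therefore, $Q'$ has more than $(\rho-\delta)|E_\theta| + 1$ trees, and in particular at least two.

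	Only edges of $E_\theta$ can leave a tree of $Q'$, and each of them leaves at most two trees.
	So some tree spans a cut of size less than
	\begin{equation*}
		\frac{2}{\rho-\delta} = \frac{k}{1-8\eta} = \frac{k}{1-\eps/2} \le (1{+}\eps)k.
	\end{equation*}
	\autoref{thm:forest} provides the sizes of these cuts, and we select a smallest one on $T$.
\end{proof}

Otherwise, all loads stay low and we meet a minimum cut.

\begin{lemma}
\label{lem:light}
	If $\lambda \le k$ and \autoref{alg:test} completes all $\tau$ iterations, then it returns a minimum cut.
\end{lemma}

\begin{proof}
	We track the potential $\Phi = \sum_{e \in E} (1{+}\eta)^{\ell(e)}$, which starts at $m$.
	Fix an iteration and let $a(e) \in \{0,1,2\}$ be the increment of $\ell(e)$ in Line~\ref{line:load}.
	The condition in Line~\ref{line:heavy} failed, so \autoref{def:relaxed} gives
	\begin{equation*}
		\sum_{e \in E} a(e)\, w(e) \le w(E_Q) + \delta \cdot w(T) \le (\rho+\delta)\, w(E).
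	\end{equation*}
	Let $y(e) = M(1{+}\eta)^{\ell(e)-\ell^*}$ be the weight before rounding.
	Then $y(e) \le w(e)$ and $y(E) \ge M$.
	This implies $w(E) \le y(E) + m \le (1{+}\eta)\, y(E)$.
	As $y(e)$ is proportional to $(1{+}\eta)^{\ell(e)}$, we obtain
	\begin{equation*}
		\sum_{e \in E} a(e)\, (1{+}\eta)^{\ell(e)} \le (1{+}\eta)(\rho+\delta)\, \Phi.
	\end{equation*}
	For $a \in \{0,1,2\}$, we have $(1{+}\eta)^a \le 1 + \eta(1{+}\eta)a$.
	The iteration thus multiplies $\Phi$ by at most $1+\eta(1{+}\eta)^2(\rho+\delta)$.
	After the last iteration, every edge satisfies
	$\ell(e) \ln(1{+}\eta) \le \ln m + \tau \eta (1{+}\eta)^2 (\rho+\delta)$.
	Using $\ln(1{+}\eta) \ge \eta/(1{+}\eta)$ and $(1{+}\eta)^3 \le 1+4\eta$, we get
	\begin{equation*}
		\ell(e) \le \frac{(1{+}\eta)\ln m}{\eta} + \tau (1{+}\eta)^3 (\rho+\delta)
			\le \frac{2\tau}{k} \Big( \eta + (1+4\eta)(1-6\eta) \Big)
			< \frac{2\tau}{k}.
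	\end{equation*}

	Let $S$ be a minimum cut.
	Since $|\partial(S)| \le k$, the final loads on $\partial(S)$ sum to less than $2\tau$.
	Hence, $\sum_{e \in \partial(S)} a(e) \le 1$ holds in some iteration.
	The increments are capped only at $2$, so in that iteration at most one edge of $Q$
	has a support that meets $\partial(S)$.
	If an edge of $Q$ has exactly one endpoint in $S$, then its support meets $\partial(S)$, because it is connected.
	At least one such edge exists as $Q$ is a spanning tree.
	Thus there is exactly one, and $S$ is a fundamental cut of $Q$.
	The cut recorded in that iteration has size $\lambda$.
\end{proof}

\subsection{Proof of \texorpdfstring{\Cref{thm:exact,thm:approx}}{the Main Theorems}}
\label{sec:mincut_proof}

We say that the test \emph{succeeds} if it returns a cut of size at most $(1{+}\eps)k$.
By \Cref{lem:heavy,lem:light}, it succeeds whenever $\lambda \le k$.
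It applies \autoref{thm:forest} at most $\tau+1$ times and therefore takes
\begin{equation}
\label{eq:test}
	O\big(\tau \cdot \delta^{-1} D \log^7 n\big) = O\big(k^2 \eps^{-3} D \log^8 n\big)
\end{equation}
rounds.
For $\eps = 1/(2k)$, success means that the cut has size at most $k$, since cut sizes are integers.
With this choice, the test decides whether $\lambda \le k$ in $O(k^5 D \log^8 n)$ rounds.
This is the second statement of \autoref{thm:exact}.

To compute a cut without knowing $\lambda$, we run the test for $k = 1,2,4,\dots$ until it succeeds.
This happens for some $k < 2\lambda$.
We then use binary search between the last failure and the first success, regarding $k = 0$ as a failure.
The search keeps a failure at the lower end and a success at the upper end,
so it does not need the outcomes to be monotone.
It stops at an integer $k$ that succeeded while $k-1$ failed.
The failure shows $k \le \lambda$, so the cut returned for $k$ has size at most $(1{+}\eps)k \le (1{+}\eps)\lambda$.
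We ran $O(\log n)$ tests, all with parameter less than $2\lambda$.

If each test uses $\eps = 1/(2k)$ for its own $k$, the final cut has size at most $k \le \lambda$ and is minimum.
By \eqref{eq:test}, this takes $O(\lambda^5 D \log^9 n)$ rounds, which proves \autoref{thm:exact}.

For \autoref{thm:approx}, we may assume $\eps \ge 1/m$.
Otherwise, $\lambda^5 \le \lambda^2 \eps^{-3}$ and the exact algorithm is fast enough.
All tests then use the accuracy $1/\lceil 1/\eps \rceil \in [\eps/2,\eps]$,
and \eqref{eq:test} gives $O(\lambda^2 \eps^{-3} D \log^9 n)$ rounds in total.

\end{document}
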